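\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\def\bC{\mathbb{C}}
\def\bP{\mathbb{P}}
\def\cG{\mathcal{G}}
\def\cJ{\mathcal{J}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\sR{\mathsf{R}}
\def\e{\epsilon}
\def\ket#1{|#1\rangle}
\def\bra#1{\langle#1|}
\def\vev#1{\langle#1\rangle}

\begin{document}

\title{Instantons with Matter and Twisted W-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider an asymptotically free or conformal $\mathcal N=2$ theory with any simple gauge group and full hypermultiplets. We prove to all instanton orders that its partition function is an overlap of two coherent states of a W-algebra, up to an elementary ambiguity which is absent when the beta function coefficient is at least three. For $B_n$, $C_n$, $F_4$ and $G_2$ the states lie in the twisted sector. For fundamental matter of small enough index, their Whittaker conditions are those of the pure coherent state of a Levi subgroup.
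\end{abstract}

\tableofcontents

\section{Introduction}

The instanton partition function \cite{Nek} of a 4d $\mathcal N=2$ gauge theory is in many cases a conformal block of a W-algebra \cite{AGT,Wyl}. For an asymptotically free theory, the block is an overlap of two coherent states \cite{Gai}.

Keller, Mekareeya, Song and Tachikawa \cite{KMST} formulated this relation for pure Yang--Mills theory with any simple group $G$, and checked it at one instanton. When $G$ is obtained by folding a simply-laced $\Gamma$ by an automorphism $\sigma$ of order $r$, their state lies in the $\sigma$-twisted sector of $W(\Gamma)$. The pure relation was proved to all orders for $\mathrm{SU}(N)$ in \cite{SV,MO}. It was proved for simply-laced $G$ in \cite{BFN}, which leaves the twisted case open.

With matter, the relation has been established for unitary groups, see e.g.\ \cite{FL,HJS,MRZ,Neg}, and tested at low orders for $\mathrm{Sp}(1)$ and $\mathrm{SO}(4)$ \cite{HKS}. Kanno and Taki \cite{KT} noticed that the Whittaker conditions with matter can involve zero modes, and asked for such states in types $BCDEFG$. For general groups and representations, the partition function has been computed from conjectural blow-up equations \cite{KKLLS}.

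In this paper we prove the relation with matter, to all orders. The argument is uniform in $G$, and our main interest is in the non-simply-laced groups.

\paragraph{The correspondence with matter:}
Let $R=\bigoplus_f R_f$ be a representation of $G$, with a mass $\mu_f$ for each summand. Normalize the Dynkin index by $I(\mathrm{adj})=2h^\vee$, and put $b=2h^\vee-I(R)$. The partition function $Z_R(q)=\sum_k q^kZ_k$ is defined in Sec.~\ref{s:gen}. It depends on the Coulomb parameter $a$ and on $\e_{1,2}$, which we take to be generic.

For small $b$ there is the familiar freedom of a $\mathrm U(1)$ factor and of a redefinition of the coupling. We call
\begin{equation}\label{elem}
Z(q)\ \longmapsto\ e^{A(q)}\,(\tilde q/q)^{\eta(a)}\,Z(\tilde q),\qquad \eta(a)=-\frac{r\,a\cdot a}{2\e_1\e_2}
\end{equation}
an \emph{elementary transformation}. Here $A=\sum_{k\ge1}q^kA_k$, where $A_k$ is a polynomial of degree at most $2-bk$ in the masses and is independent of $a$. The series $\tilde q=q+O(q^2)$ is independent of $a$ and the masses, and $\tilde q=q$ unless $b=0$. For $b\geq3$ the only such transformation is the identity.

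\begin{theorem}\label{main}
Let $G$ be any simple group. To each representation $R$ there correspond a ket $\ket R$ and a bra $\bra R$ of the completed twisted Verma module of $W(\Gamma)$, specified in Definition~\ref{def}. If $b=2h^\vee-I(R_1)-I(R_2)\ge0$, then
\begin{equation}\label{agt}
Z_{R_1\oplus R_2}(q)=\sum_{k\ge0}q^k\,\vev{R_1|R_2}_k
\end{equation}
up to an elementary transformation, where the subscript denotes the contribution of level $k$. In particular, \eqref{agt} is an equality for $b\ge3$.

If $I(R)<h^\vee$, the state $\ket R$ is unique. It is then annihilated by all but finitely many positive modes of the generators, and it is determined by the Whittaker conditions \eqref{rel}.
\end{theorem}

The case $R_1=R_2=0$ is the conjecture of \cite{KMST}. We need it as an input and include a proof. As there, the normalization of one W-current is fixed by the one-instanton term of the pure theory.

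\paragraph{Explicit coherent states:}
For fundamental matter the states have a direct description. Let $L$ be one of the Levi subgroups in Table~\ref{tab}. Let $\ket{\cG_L}$ be its pure coherent state, with a suitable nonzero constant eigenvalue, tensored with the vacuum of the remaining free bosons.

\begin{table}
\centering\small
\begin{tabular}{c|c|c|c|c||c|c|c}
$G$&$\Gamma$&$r$&$h^\vee$&twisted $w_i$&$R$&$L$&Higgs locus\\ \hline
$B_n$&$A_{2n-1}$&2&$2n-1$&$3,5,\dots,2n-1$&$N\times(\mathbf{2n+1})$&$B_{n-N}$&$a_f=\mu_f$\\
$C_n$&$D_{n+1}$&2&$n+1$&$n+1$&$N\times\mathbf{2n}$&$C_{n-N}$&$a_f=\mu_f$\\
$G_2$&$D_4$&3&4&$4,4$&$\mathbf 7$&$A_1$&$a_1=\mu$\\
$F_4$&$E_6$&2&9&$5,9$&$\mathbf{26}$&$A_2$&$a_1=\frac{a_2+a_3+a_4}3=\mu$
\end{tabular}
\caption{The weights $w_i$ of the generators which are not $\sigma$-invariant, and the data for Theorem~\ref{levi}. We take $N\le n-2$ for $B_n$ and $N\le n-1$ for $C_n$. The subgroups $A_1$ and $A_2$ are generated by long roots. The coordinates $a_f$ are defined in Sec.~\ref{s:explicit}.}\label{tab}
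\end{table}

\begin{theorem}\label{levi}
On the Higgs locus of Table~\ref{tab}, the positive modes of $W(\Gamma)$ satisfy
\begin{equation}\label{leviW}
W^{(w_i)}_k\ket{\cG_L}=f_{i,k}\ket{\cG_L}\qquad(k>0)
\end{equation}
for unique polynomials $f_{i,k}$ in the following variables:
\begin{itemize}
\item the masses, for $B_n$ and $C_n$, with the generators obtained from the Miura transform;
\item $\mu$ and $W^{(2)}_0$, for $G_2$;
\item $\mu$, $W_0^{(2)}$ and $W_0^{(6)}$, for $F_4$.
\end{itemize}
For generic $a$, unrelated to the masses, the same equations have a unique solution of the form $\ket a+\cdots$, and this solution is $\ket R$.
\end{theorem}

We do not treat half-hypermultiplets, and we do not compute $A$ or $\tilde q$. When $I(R)\ge h^\vee$ the state $\ket R$ is not unique, and Theorem~\ref{main} holds for every choice.

\paragraph{Method:}
We show that both sides of \eqref{agt} obey the same residue recursion. This strategy was used for $\mathrm{SU}(2)$ in \cite{Pog,FL,HJS}, and a residue formula for $\mathrm{SU}(N)$ was derived in \cite{SB}. On the gauge theory side we follow Braverman's proposal \cite{Br} to view $Z$ as a $J$-function of the affine Grassmannian, and apply Givental's localization argument \cite{Giv1}. On the W-algebra side we use one Virasoro algebra for each simple root, as in \cite{KMST,MO,BFN}. The construction of $\ket R$ from the pure state is modelled on the quantum Lefschetz theorem of Coates and Givental \cite{CG}.

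\bigskip

Sec.~\ref{s:inst} derives the recursion for the partition function. Sec.~\ref{s:free} sets up the twisted Fock modules. Sec.~\ref{s:states} constructs the states and proves the two theorems. Three longer arguments are placed in the appendices.

\section{Instanton calculation with matter}\label{s:inst}

\subsection{Generalities}\label{s:gen}

Let $\mathfrak h$ be the Cartan subalgebra of $\Gamma$, with roots of squared length 2. The parameter $a$ lies in $\mathfrak t=\mathfrak h^\sigma$. A root $\alpha$ of $G$ is the sum of a $\sigma$-orbit $O_\alpha$ of mutually orthogonal roots of $\Gamma$ \cite[App.~A]{KMST}. Put
\begin{equation}
\alpha^\vee=\alpha/|O_\alpha|,\qquad r_\alpha=r/|O_\alpha|,\qquad \e=\e_1+\e_2 .
\end{equation}
Thus $r_\alpha=1$ for long roots and $r_\alpha=r$ for short ones. For simply-laced $G$ we take $\Gamma=G$ and $r=1$.

A \emph{wall} $H=(\alpha,m,n)$, with $\alpha$ a root and $m,n\ge1$, is the hyperplane $h_H=0$. Here
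\begin{equation}
h_H=m\e_1+n\e_2-\alpha\cdot a,\qquad \ell_H=r_\alpha mn,\qquad a^H=a-n\e_2\alpha^\vee .
\end{equation}
We call $\ell_H$ the level of the wall, and call the wall positive, negative or simple when $\alpha$ is. The \emph{degree} of a rational function is the degree of its numerator minus that of its denominator, in $a$ and the masses, at fixed $\e_{1,2}$.

To include matter we must extend the bundle of Dirac zero modes over the small instantons. We do this with stable maps, taking $G$ simply connected. Let $M_k$ parametrize the following data:
\begin{itemize}
\item a nodal curve $C$ of genus zero, with a degree one map $\pi:C\to\bP^1_x$ which is an isomorphism near $x=\infty$;
\item a $G$-bundle $E$ of instanton number $k$ on $C\times\bP^1_y$, trivialized along $D=\{x=\infty\}\cup\{y=\infty\}$.
\end{itemize}
Each contracted component of $C$ with fewer than three nodes must carry positive instanton number. Appendix~\ref{a:moduli} proves the following.

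\begin{prop}\label{moduli}
$M_k$ is a smooth Deligne--Mumford stack of dimension $2h^\vee k$, in which the instanton moduli space is open and dense. The spaces $V_R=H^1(E_R(-D))$ form a vector bundle of rank $kI(R)$, and $V_{\mathrm{adj}}$ is the tangent bundle relative to the stack of pairs $(C,\pi)$. For a faithful representation of $G$, the embedding of the instanton moduli space into the affine ADHM quotient extends to a proper map on $M_k$.
\end{prop}

Let the torus act by $a$ on the trivialization, and with weights $\e_1,\e_2$ on the tangent space at $x=y=0$. We define
\begin{equation}\label{Z}
Z_R(q)=\sum_k q^k\int_{M_k}\prod_f\prod_{\xi}(\mu_f-\xi),
\end{equation}
where $\xi$ runs over the equivariant Chern roots of $V_{R_f}$. The physical masses are $\mu_f-\e/2$. The coefficient $Z_k$ is Weyl invariant, polynomial in the masses, and homogeneous of total degree $-bk$ in $(a,\mu,\e_1,\e_2)$. For $R=0$, properness shows that $Z_k$ is the equivariant volume of the Uhlenbeck space. This is the limit of the Hilbert series used in \cite{KMST}.

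\subsection{Residues}

For a wall $H=(\alpha,m,n)$, let $\cV_H(R)$ be the multiset of the linear forms
\begin{equation}
\lambda\cdot a-i\e_1-j\e_2,\qquad 0\le i<(\lambda\cdot\alpha^\vee)m,\quad 0\le j<(\lambda\cdot\alpha^\vee)n,
\end{equation}
where $\lambda$ runs over the weights of $R$ with $\lambda\cdot\alpha^\vee>0$. It has $\ell_HI(R)$ elements. Write $\chi_R(a)=\mathrm{tr}_R\,e^a$. Pairing $\lambda$ with $s_\alpha\lambda$ gives, on $H$,
\begin{equation}\label{char}
\sum_{\xi\in\cV_H(R)}e^\xi=\frac{\chi_R(a)-\chi_R(a^H)}{(1-e^{-\e_1})(1-e^{-\e_2})}.
\end{equation}
We set
\begin{equation}\label{PH}
P_H=\prod_f\prod_{\xi\in\cV_H(R_f)}(\mu_f-\xi),\qquad \rho_H=\sideset{}{'}\prod_{\xi\in\cV_H(\mathrm{adj})}\xi^{-1}.
\end{equation}
The prime omits the single element which vanishes on $H$, namely $\lambda=\alpha$, $(i,j)=(m,n)$.

\begin{prop}\label{res}
$Z_k$ has poles only at $\e_1=0$, at $\e_2=0$ and on the walls. The poles on the walls are simple, and
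\begin{equation}\label{rec}
\lim_{h_H\to0}h_HZ_k(a)=\rho_HP_H\,Z_{k-\ell_H}(a^H).
\end{equation}
Each coefficient of $\log Z_R$ has at most a simple pole at $\e_1=0$, and is $O(\e_1^{-2})$ as $\e_1\to\infty$.
\end{prop}

\begin{proof}
At a torus fixed point of $M_k$, the bundle is trivial on the main component of $C$, and a tree is attached at $x=0$. By Appendix~\ref{a:moduli}, the tree is a stable map to the affine Grassmannian which sends the attaching point to the base point. The fixed points of the Grassmannian are isolated. Its invariant curves through the base point are labelled by pairs $(\alpha,n)$ with $n\ge1$, and have tangent weight $n\e_2-\alpha\cdot a$. At the far end of such a curve, the torus acts on the fibre over $y=0$ by $a-n\e_2\alpha^\vee$.

By a \emph{branch} of type $H=(\alpha,m,n)$ we mean an $m$-fold cover of this curve, together with whatever is attached at its far end. The cover has tangent weights $-\omega_H$ and $\omega_H$ at its near and far ends, where $\omega_H=(\alpha\cdot a-n\e_2)/m$.

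In K-theory, $V_R$ is a sum over the branches, and each summand has two parts. The first is the cohomology on the cover times $\bP^1_y$, twisted down at the near end and at $y=\infty$. It would vanish for the trivial bundle. The fibre of $E$ differs from that of the trivial bundle at just one of the four fixed points of this surface. The Lefschetz formula therefore gives the character \eqref{char}, with $\e_1$ replaced by $\omega_H$. In particular the cover has instanton number $\ell_H$. The second part belongs to the rest of the branch. Translating the far end to the base point by the loop group turns this rest into a fixed point of a smaller $M_{k'}$, with parameters $(a^H,\omega_H,\e_2)$.

For the adjoint representation, the vanishing weight of the first part cancels the scaling automorphism of the cover. The node at the far end cannot move, so a factor $1/\omega_H$ is missing in comparison with $M_{k'}$. If nothing is attached there, the cover has an extra infinitesimal automorphism of weight $\omega_H$, with the same effect. After dividing by the order of the deck group, the branches of type $H$ contribute
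\begin{equation}
T_H=\frac{\omega_H}m\,q^{\ell_H}\rho_HP_H\,Z_R(a^H)\Big|_{\e_1=\omega_H}.
\end{equation}

The main component meets either a single branch, or a component mapped to the base point which carries $s\ge2$ branches. The position of the node on the main component gives a factor $1/\e_1$. Including the smoothings of the nodes, we obtain
\begin{equation}\label{vertex}
Z_R=1+\frac{t(\e_1)}{\e_1}+\sum_{s\ge2}\frac1{s!}\int_{\overline{\mathcal M}_{0,s+1}}\frac{\prod_{i=1}^st(-\psi_i)}{\e_1(\e_1-\psi_0)},
\qquad t(z)=\sum_H\frac{T_H}{z-\omega_H}.
\end{equation}
The $T_H$ do not depend on $\e_1$, and $h_H=m(\e_1-\omega_H)$. This locates all poles involving $\e_1$, and gives both \eqref{rec} and the decay at $\e_1=\infty$.

The ring of the ADHM quotient is generated by traces of words in $B_1,B_2$ and by the entries of $J(\text{word})I$. The only weights of these generators which do not involve $\e_1$ are multiples of $\e_2$. By properness, the only other possible pole is therefore $\e_2=0$.

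Finally, \eqref{vertex} says that $\e_1Z_R$ lies on the Lagrangian cone of the Gromov--Witten theory of a point. Hence $Z_R$ equals $e^{u/\e_1}$ times a power series in $\e_1$, with $u$ independent of $\e_1$ \cite{Giv2}. This proves the claim about $\log Z_R$.
\end{proof}

The same proof applies to the pure theory with an insertion of a homogeneous part of
\begin{equation}
\chi_R(a)-(1-e^{-\e_1})(1-e^{-\e_2})\,\mathrm{ch}\,V_R .
\end{equation}
By \eqref{char}, this insertion turns into the same insertion at $a^H$ when we take the residue. The traces $\mathrm{tr}_R\,a^j$ span the Weyl invariant polynomials. So for every such polynomial $p$, the pure recursion has a Weyl invariant solution
\begin{equation}\label{Zp}
Z[p]=p(a)+O(q),
\end{equation}
whose only poles in $a$ are simple poles on the walls.

\subsection{Behaviour at large $a$}

\begin{prop}\label{growth}
Let $b\ge0$. Then
\begin{equation}\label{logZ}
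\deg\,(\log Z_R)_k\le2-bk .
\end{equation}
Suppose that another Weyl invariant series $1+O(q)$ is polynomial in the masses, has at most simple poles in $a$, all on walls, and satisfies \eqref{rec} and \eqref{logZ}. Then it differs from $Z_R$ by an elementary transformation.
\end{prop}

\begin{proof}
On $H$ we have $\eta(a^H)=\eta(a)+\ell_H$. Hence elementary transformations preserve \eqref{rec}, and they clearly preserve \eqref{logZ}. If two series with these properties agree below order $k$, their difference at order $k$ has no poles on the walls. It is thus an invariant polynomial of degree at most $2-bk$. Such a polynomial is $A_k(\mu)+c\,\eta(a)$, with $c=0$ unless $b=0$, and is removed by \eqref{elem}. So the second claim follows from the first.

For the first claim, let $Z'$ be $Z_R$ with $\e_1$ and $\e_2$ exchanged. It also satisfies \eqref{rec}, because $a-m\e_1\alpha^\vee=s_\alpha a^H$ on $H$. Its logarithm has at most a simple pole at $\e_2=0$. Suppose that $Z'$ has been made to agree with $Z_R$ below order $k$ by a transformation \eqref{elem} in which the $\e_1\e_2A_j$ are polynomials and $\tilde q$ has numerical coefficients. Then
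\[
D_k=(\log Z_R)_k-(\log Z')_k=Z_k-Z'_k
\]
has no poles on the walls, so it is a Laurent polynomial in $\e_1,\e_2$.

For $j\ge2$, the coefficient of $\e_2^{-j}$ in $(\log Z_R)_k$ equals that in $D_k$, so it is a Laurent polynomial in $\e_1$. By Proposition~\ref{res}, it has at most a simple pole at $\e_1=0$ and is $O(\e_1^{-2})$ at infinity. It therefore vanishes. Thus $\e_1\e_2(\log Z_R)_k$ has poles only on the walls, and homogeneity gives \eqref{logZ}. By symmetry the same holds for $Z'$, so $\e_1\e_2D_k$ is a homogeneous polynomial of total degree $2-bk$. We can remove it and continue the induction.
\end{proof}

\section{Free fields in the twisted sector}\label{s:free}

\subsection{Twisted Fock modules}

We count levels in units of $1/r$, so our mode $W_k$ is the mode $W_{k/r}$ of \cite{KMST}. The twisted bosons have modes $\cJ^u_k$, for $u\in\mathfrak h$ and $k\in\mathbb Z$, with
\begin{equation}
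\cJ_k^{\sigma u}=e^{2\pi ik/r}\cJ^u_k,\qquad
[\cJ^u_k,\cJ^{u'}_l]=-\e_1\e_2\,\frac kr\,(u_{(k)}\cdot u')\,\delta_{k+l,0},\qquad \cJ^u_0=u\cdot a .
\end{equation}
Here $u_{(k)}$ is the projection of $u$ to the eigenspace $\sigma=e^{2\pi ik/r}$. The background charge is absorbed in the zero mode. We regard the Fock module $F(a)=\bigoplus_k F_k$, with vacuum $\ket a$, as the polynomial ring in the $\cJ_{-k}$, $k>0$. We extend the degree by giving every oscillator degree one.

We use two standard facts about $W(\Gamma)$ at generic level \cite{FF,FBZ}.
\begin{itemize}
\item It is freely generated by currents $W^{(w_i)}=p_i(\cJ)+(\text{terms with fewer bosons})$, where the $p_i$ are basic Weyl invariants of $\Gamma$. We choose these currents to be eigenvectors of $\sigma$.
\item For each simple root of $\Gamma$, every element of $W(\Gamma)$ is built from the Virasoro current of the boson along that root and from the orthogonal bosons.
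\end{itemize}
Passing to the twisted sector adds only terms with fewer bosons. So $W_k^{(w_i)}$ has degree $w_i$, and its top part is the corresponding mode of $p_i(\cJ)$.

By a \emph{W-operator} we mean a polynomial in the modes of elements of $W(\Gamma)$ and in some parameters of degree one, such as the masses, which changes the level by a definite amount.

\subsection{Reflections and null vectors}

Let $\alpha$ be a simple root of $G$ and let $\beta\in O_\alpha$. The modes $\tilde\cJ_n=|O_\alpha|\,\cJ^\beta_{r_\alpha n}$ form an ordinary boson, with $[\tilde\cJ_n,\tilde\cJ_{-n}]=-2\e_1\e_2n$ and zero mode $x=\alpha\cdot a$. Accordingly $F(a)=F^\alpha(x)\otimes F^\perp$. Up to normalization and an additive constant, the modes of the Virasoro currents of all the roots in $O_\alpha$ are
\begin{equation}
\tfrac14\sum_j:\!\tilde\cJ_j\tilde\cJ_{n-j}\!:-\tfrac12\,\e\, n\,\tilde\cJ_n .
\end{equation}
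For a long root, this is the passage to the cover with coordinate $z^{1/r}$ \cite{BDM}. It follows that a Virasoro homomorphism between two modules $F^\alpha$, tensored with the identity of $F^\perp$, commutes with all W-operators.

Recall two facts about the Virasoro algebra for irrational $\e_1/\e_2$ \cite{IK}. First, the map from the Verma module to $F^\alpha(x)$ has determinant proportional to $\prod_{m,n\geq1}(x+m\e_1+n\e_2)^{\mathsf p_0(N-mn)}$ at level $N$, where $\mathsf p_0$ counts partitions. Second, at $x=m\e_1+n\e_2$ the Verma module has exactly one proper nonzero submodule. This submodule starts at level $mn$ and is isomorphic to $F^\alpha(m\e_1-n\e_2)$.

The Verma module is even in $x$, so we obtain a reflection operator
\begin{equation}
\sR_\alpha(a):F(a)\to F(s_\alpha a),\qquad \sR_\alpha\ket a=\ket{s_\alpha a}.
\end{equation}
It is regular and invertible away from the walls $(\pm\alpha,m,n)$. On $H=(\alpha,m,n)$ it is regular, and its kernel is the image of an embedding $S_H:F(a^H)\to F(a)$ which raises the level by $\ell_H$. At each level, the order of vanishing of $\det\sR_\alpha$ equals the dimension of this kernel. So the inverse has a simple pole,
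\begin{equation}\label{SS}
\lim_{h_H\to0}h_H\,\sR_\alpha(a)^{-1}=S_HS_H^*,\qquad S_H^*:F(s_\alpha a)\twoheadrightarrow F(a^H).
\end{equation}
The maps $\sR_\alpha$, $S_H$ and $S_H^*$ commute with all W-operators.

\subsection{Families of states}

Let $v(a)=\sum_kv_k(a)$, with $v_k\in F_k$ rational in $a$ and polynomial in the parameters. We call $v$ \emph{admissible} if $\sR_\alpha v(a)=v(s_\alpha a)$ for all simple $\alpha$, and if its poles lie on positive walls. We say that it has \emph{fusion factors} $f_H$ if, on every simple wall,
\begin{equation}\label{fus}
S_H^*\,v(s_\alpha a)=f_H(a)\,v(a^H).
\end{equation}
By \eqref{SS}, this is equivalent to
\begin{equation}\label{vres}
\lim_{h_H\to0}h_H\,v(a)=f_H\,S_H\,v(a^H).
\end{equation}
Any positive root can be brought to a simple one by simple reflections which lower its height. The corresponding reflection operators are regular and invertible at a generic point of the wall. Therefore \eqref{vres} controls the poles on all positive walls. Applying a W-operator preserves admissibility and the fusion factors.

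A bra $u$ is admissible if $u(s_\alpha a)\sR_\alpha=u(a)$ and its poles lie on negative walls. Its fusion factors are defined by $u(a)S_H=\tilde f_H\,u(a^H)$; they are its couplings to the null vectors. Every statement below about kets has a counterpart for bras. The proof is the same, with the signs of the modes and of the walls reversed.

The vacuum eigenvalues of the zero modes $W_0^{(w_i)}$ are Weyl invariant, and their top parts are basic invariants of $G$. So for each invariant polynomial $y(a)$ we can fix a polynomial $\hat y$ in the zero modes, of the same degree, with $\hat y\ket a=y(a)\ket a$. A \emph{creation operator of level $k$} is a sum $Y=\sum_XX\hat y_X$, where $X$ runs over the ordered monomials of level $k$ in the negative modes of the generators. For $k>0$, a nonzero $Y$ has degree at least 2. Appendix~\ref{a:det} proves the following.

\begin{lemma}\label{poly}
\textup{(a)} The vectors $X\ket a$ form a basis of $F(a)$ away from the negative walls. Likewise the bras $\bra aX$, with $X$ an ordered monomial in positive modes, form a basis of the dual away from the positive walls.

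\textup{(b)} An admissible vector of level $k$ which is killed by all $S_H^*$ is polynomial in $a$.

\textup{(c)} An admissible polynomial vector $v$ of level $k$ equals $Y\ket a$, for a creation operator $Y$ with $\deg Y\le\deg v$.
\end{lemma}

In particular, $F(a)$ is the twisted Verma module for generic $a$.

A \emph{state of order $\delta$} is an admissible family $v=\ket a+\cdots$ which has fusion factors and satisfies
\begin{equation}\label{order}
\deg\,(\log v)_k\le2-\delta k .
\end{equation}
The logarithm is taken in the completed polynomial ring $F$. This is a semiclassical condition: it says that $\log v$ is of order $1/\e_1\e_2$ once the dimensions are restored. Write $\|g\|=\sup_k(\deg g_k+\delta k)$, so that \eqref{order} reads $\|\log v\|\le2$.

\begin{lemma}\label{wkb}
Let $v$ satisfy \eqref{order}, and let $\cO$ be a W-operator of degree at most $d$ which lowers the level by $k\in\mathbb Z$.

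\textup{(a)} We have $\|v^{-1}\cO v\|\le d-\delta k$. If $d-\delta k\le2$, then $e^{\cO}v$ also satisfies \eqref{order}, whenever it is defined as a formal series.

\textup{(b)} If $v$ is a state of order $\delta$, there are creation operators $Y_j$ of level $j$ such that
\begin{equation}\label{rel}
\cO v=\sum_{j\ge0}Y_jv,\qquad \deg Y_j\le d-\delta(k+j).
\end{equation}
\end{lemma}

\begin{proof}
(a) Put $\Phi=\log v$. On $e^\Phi g$, an annihilator $\partial$ acts by $g\mapsto\partial g+(\partial\Phi)g$. Hence every mode $\cJ_l$ increases $\|g\|$ by at most $1-\delta l$, which gives the first claim. Writing $e^{t\cO}v=e^{\Phi_t}$, we have $\partial_t\Phi_t=e^{-\Phi_t}\cO e^{\Phi_t}$. The second claim follows order by order in $t$.

(b) The family $\cO v$ has the same fusion factors as $v$. By \eqref{fus}, its lowest nonzero component, of level $j$ say, is killed by all $S_H^*$. By (a) and Lemma~\ref{poly}, this component is $Y_j\ket a$ with the stated bound on the degree. Subtract $Y_jv$ and repeat.
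\end{proof}

For $\delta\ge1$ the sum in \eqref{rel} is finite, and it vanishes when $\delta k>d$. The equations \eqref{rel} for the positive modes of the generators determine $v$ level by level, by Lemma~\ref{poly}(a).

\begin{lemma}\label{overlap}
Let $u$ and $v$ be an admissible bra and ket with fusion factors $\tilde f_H$ and $f_H$. Then $\vev{u|v}_k$ is Weyl invariant, its poles are simple and lie on walls, and on a simple wall
\begin{equation}
\lim_{h_H\to0}h_H\vev{u|v}_k=\tilde f_Hf_H\,\vev{u|v}_{k-\ell_H}(a^H).
\end{equation}
If $u$ and $v$ are states of orders $\delta_1$ and $\delta_2$, then $\sum_kq^k\vev{u|v}_k$ satisfies \eqref{logZ} with $b=\delta_1+\delta_2$.
\end{lemma}

\begin{proof}
Weyl invariance is immediate. On a simple wall $u$ is regular, so the residue follows from \eqref{vres}. Every wall is conjugate to a simple one.

By Wick's theorem, the logarithm of the overlap is a sum over connected bipartite graphs, whose vertices are the terms of $\log u$ and $\log v$. A vertex of level $j$ and valence $n$ has a coefficient of degree at most $2-\delta_ij-n$. A graph of level $k$ with $\mathsf V$ vertices and $\mathsf E\ge\mathsf V-1$ edges thus has degree at most $2\mathsf V-2\mathsf E-bk\le2-bk$.
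\end{proof}

\section{Hypermultiplets and coherent states}\label{s:states}

\subsection{The state of the pure theory}

By Table~\ref{tab} and the list of Casimir degrees, every positive mode $W^{(w_i)}_k$ has $w_i\le h^\vee k$. Equality holds for exactly one mode, $W_1^{(h^\vee)}$. The state $\ket\cG=\ket a+\cdots$ of \cite{KMST} is defined by
\begin{equation}\label{pure}
W_1^{(h^\vee)}\ket\cG=\ket\cG,\qquad W^{(w_i)}_k\ket\cG=0\quad\text{for all other positive modes.}
\end{equation}

\begin{lemma}\label{purelemma}
$\ket\cG$ exists, is unique, and is a state of order $h^\vee$.
\end{lemma}

\begin{proof}
For an ordered monomial $X$ in positive modes, we must have $\bra aX\ket\cG=1$ if $X$ is a power of $W_1^{(h^\vee)}$, and $\bra aX\ket\cG=0$ otherwise. By Lemma~\ref{poly}(a) this defines a unique family, which is admissible.

Consider $\bra aXW_s^{(w_i)}$, of total level $k$. Its degree is at most $h^\vee k$. Reordering the modes changes it by a polynomial admissible bra of degree less than $h^\vee k$. By Lemma~\ref{poly}(c), the expansion of this correction does not contain $(W_1^{(h^\vee)})^k$, so it vanishes on $\ket\cG$. This proves \eqref{pure}. The vector $S_H^*\ket{\cG(s_\alpha a)}$ solves \eqref{pure} in $F(a^H)$, so by uniqueness there are fusion factors.

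It remains to bound $\Phi=\log\ket\cG$. We argue as for Airy structures, cf.\ \cite{BBCC}. Assume \eqref{order} below level $k$. The component of level $k-s$ of $e^{-\Phi}W_s^{(w_i)}e^\Phi$ is $W_s^{(w_i)}\Phi_k$ plus terms built from the lower $\Phi_j$. By \eqref{pure} and Lemma~\ref{wkb}(a),
\[
\deg W_s^{(w_i)}\Phi_k\le w_i-h^\vee k\qquad(s>0).
\]
Let $s$ be the largest level of an oscillator in the top part $\Phi_k^{\rm top}$. The part of $W^{(w_i)}_s\Phi_k$ of degree $\deg\Phi_k+w_i-2$ is then $(dp_i(a)\cdot\cJ_s)\Phi_k^{\rm top}$. No root of $\Gamma$ vanishes on $\mathfrak t$, so the $dp_i(a)$ are linearly independent. Hence this expression is nonzero for some $i$, and $\deg\Phi_k\le2-h^\vee k$.
\end{proof}

Let $\kappa_H$ and $\tilde\kappa_H$ be the fusion factors of $\ket\cG$ and $\bra\cG$. Appendix~\ref{a:match} proves the following.

\begin{prop}\label{match}
After a constant rescaling of $W^{(h^\vee)}$, we have $\tilde\kappa_H\kappa_H=\rho_H$ on every simple wall.
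\end{prop}

\subsection{The state of a hypermultiplet}

\begin{definition}\label{def}
$\ket R$ is a state of order $h^\vee-I(R)$ with fusion factors $\kappa_HP_H$, where $P_H$ is the polynomial \eqref{PH}. The bra $\bra R$ has the same order and fusion factors $\tilde\kappa_HP_H$.
\end{definition}

\begin{prop}\label{exist}
These states exist for every $R$, and they are unique if $I(R)<h^\vee$.
\end{prop}

\begin{proof}
Put $\delta=h^\vee-I(R)$. We first allow Laurent series in the $\mu_f^{-1}$, with $\deg\mu_f^{-1}=-1$. Lemmas~\ref{poly} and~\ref{wkb} apply coefficient by coefficient.

By \eqref{char}, the power sums of $\cV_H(R_f)$ have the form
\[
\sum_\xi\xi^j=c_{f,j}(a)-c_{f,j}(a^H),
\]
where $c_{f,j}$ is an invariant polynomial of degree at most $j+2$ which does not depend on $H$. Therefore
\begin{equation}
P_H=\prod_f\mu_f^{\ell_HI(R_f)}\;e^{\Omega(a^H)-\Omega(a)},\qquad \Omega=\sum_f\sum_{j\ge1}\frac{c_{f,j}(a)}{j\,\mu_f^j}.
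\end{equation}
The series $\Omega$ is the large mass expansion of the one-loop term, and it has degree at most 2.

The family $e^{\hat\Omega}\ket\cG$ has fusion factors $\kappa_H$. Hence $e^{-\Omega(a)}e^{\hat\Omega}\ket\cG$ has fusion factors $\kappa_He^{\Omega(a^H)-\Omega(a)}$. It starts with $\ket a$, and has order $h^\vee$ by Lemma~\ref{wkb}(a). Multiply its component of level $k$ by $\prod_f\mu_f^{kI(R_f)}$. The result $v$ has order $\delta$ and fusion factors $\kappa_HP_H$.

It remains to remove the negative powers of the masses. Suppose that $v$ is polynomial in the masses below level $k$. Let $v_k^-$ consist of the terms of $v_k$ in which some mass has a negative exponent. Since $P_H$ is a polynomial, \eqref{fus} shows that all $S_H^*$ kill $v_k^-$. Moreover $v_k^-$ is also the corresponding part of $(\log v)_k$. By Lemma~\ref{poly}, $v_k^-=Y\ket a$ with $\deg Y\le2-\delta k$.

Now replace $v$ by $e^{-Y}v$. This preserves the fusion factors and the lower levels, and it preserves the order by Lemma~\ref{wkb}(a). The component of level $k$ is now polynomial in the masses. The process converges level by level to a state $\ket R$.

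If two such states first differ at level $k$, the difference is $Y\ket a$ with $\deg Y\le2-\delta k$. For $\delta\ge1$ this forces $Y=0$.
\end{proof}

\subsection{Comparison}

The polynomial $P_H$ is multiplicative under direct sums of representations. By Lemma~\ref{overlap} and Proposition~\ref{match}, the series $\sum_kq^k\vev{R_1|R_2}_k$ therefore satisfies the recursion \eqref{rec} for $R_1\oplus R_2$ on the simple walls. By Weyl invariance it does so on all walls. The orders of the two states add up to $b$, so the series also satisfies \eqref{logZ}. Proposition~\ref{growth} now gives \eqref{agt}. The remaining claims of Theorem~\ref{main} are Proposition~\ref{exist} and Lemma~\ref{wkb}(b). \qed

\subsection{Explicit Whittaker conditions}\label{s:explicit}

We now prove Theorem~\ref{levi}. Put $a_f=\lambda_f\cdot a$, where the $\lambda_f$ are as follows.
\begin{itemize}
\item For $B_n$ and $C_n$, they are the positive weights of the defining representation, in decreasing order.
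\item For $G_2$, $\lambda_1$ is the highest short root.
\item For $F_4$, they are orthogonal short roots, and the simple roots are $\lambda_2-\lambda_3$, $\lambda_3-\lambda_4$, $\lambda_4$ and $\frac12(\lambda_1-\lambda_2-\lambda_3-\lambda_4)$.
\end{itemize}

A connected set of simple roots defines a subgroup $L$ and a factorization $F=F_L\otimes F^\perp$. All results above apply to $F_L$. When $L$ has only long roots, we apply them with $r=1$ on the cover.

\begin{lemma}\label{higgs}
Let $v$ be a state of order $\delta\ge2$. Substitute for one of its parameters a linear form in $a$ which vanishes on the coroots of $L$. Suppose that the result has poles only on walls of $L$. Then it equals $v_L\otimes\ket0$, where $v_L$ is a state of order $\delta$ for $L$. The components of $a$ orthogonal to $L$ are now parameters.
\end{lemma}

\begin{proof}
The substitution preserves \eqref{order}, as well as the reflection and fusion properties for the roots of $L$. Let $k$ be the lowest level at which an oscillator of $F^\perp$ appears. Consider the coefficient in $v_k$ of a nonconstant monomial in these oscillators. It is an admissible vector of $F_L$ killed by all $S_H^*$, so it is a polynomial. It is also a coefficient of $(\log v)_k$, so its degree is at most $1-\delta k<0$. Hence it vanishes.
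\end{proof}

By \eqref{vres} and the remark after it, the residue of $\ket R$ on any positive wall is divisible by $P_H$. Let $\lambda$ be a weight of $R_f$. Then $P_H$ contains the factor $\mu_f-\lambda\cdot a$ whenever $\lambda\cdot\alpha^\vee>0$. So Lemma~\ref{higgs} applies to the substitution $\mu_1=a_1$. For $B_n$ and $C_n$ it then applies successively to $\mu_2=a_2,\dots,\mu_N=a_N$.

In each row of Table~\ref{tab} we have $\delta=h^\vee-I(R)=h^\vee(L)$. By \eqref{rel}, a state of this order for $L$ satisfies \eqref{pure}, with the eigenvalue $1$ replaced by a constant. Thus for $B_n$, $C_n$ and $G_2$,
\begin{equation}\label{restrict}
\ket R=\ket{\cG_L}\quad\text{on the Higgs locus.}
\end{equation}
We show the same for $F_4$ below.

It then suffices to prove that $\ket R$ satisfies equations of the form \eqref{leviW}, and that the $f_{i,k}$ are determined by restriction to the Higgs locus. The constant eigenvalue is then nonzero. Otherwise all $f_{i,k}$ would vanish and $\ket R$ would equal $\ket a$, whereas its fusion factors are nonzero.

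For the classical groups we will use the following observation.

\begin{lemma}\label{transfer}
Let $G=B_n$ or $C_n$, let $v$ be a state, and let $Y$ be a finite sum of creation operators of degree less than $2n$. If $Yv=0$ at $\mu_1=a_1$, then $Y=0$.
\end{lemma}

\begin{proof}
Let $\sum_XX\hat y_X$ be the part of $Y$ of lowest level. Each $y_X$ vanishes at $\mu_1=a_1$. By Weyl invariance it vanishes at all $2n$ values $\mu_1=\pm a_j$, so it is zero.
\end{proof}

\subsubsection{$B_n$}

Let $U^{(2)},\dots,U^{(2n)}$ be the coefficients of the Miura operator of $W(A_{2n-1})$ \cite[Sec.~3.1]{KMST}. The generators $W^{(j)}$ are their projections to the eigenspaces $\sigma=(-1)^j$. We claim that, on the state, $U^{(j)}_1$ acts by a polynomial in the parameters and $U^{(j)}_k$ acts by zero for $k\ge2$.

We use induction on the number of substitutions still to be made. When none is left, $\delta=2n-1$ and the claim follows from \eqref{rel}.

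For the inductive step, separate the first and last factors of the Miura operator. This writes $U^{(j)}$ as a linear combination of $1$, the Miura currents of $A_{2n-3}$ and their derivatives. The coefficients are built from the orthogonal bosons. On $v_L\otimes\ket0$, the positive modes of the coefficients vanish and their zero modes are polynomials in $a_1$. So the claim holds at $\mu_1=a_1$. The operators $Y_j$ in \eqref{rel} have degree at most $2n-\delta$, so Lemma~\ref{transfer} extends the claim to all $\mu_1$.

This argument also computes the eigenvalues. The outer factors of the Miura operator have zero modes $\pm a_f/2$. To leading order in the masses,
\begin{equation}
\sum_jx^{2n-j}\,W_1^{(j)}\ket R\ \propto\ x\prod_{f=1}^N(4x^2-\mu_f^2)\,\ket R .
\end{equation}

\subsubsection{$C_n$}

The generators of $W(D_{n+1})$ are the Pfaffian current $\mathrm{Pf}$, of weight $n+1$, and currents extracted from its operator product with itself \cite[Sec.~3.1]{KMST}. Let $\mathcal S$ be the span of all coefficients of this operator product, singular or not, and of their derivatives. We claim that $\mathrm{Pf}_1$ and the modes $U_2$, for $U\in\mathcal S$, act on the state by polynomials in the parameters, and that the higher modes act by zero.

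When no substitution is left, $\delta=n+1$. The elements of $\mathcal S$ have degree at most $2\delta$, so the claim follows from \eqref{rel}.

For the inductive step, the Miura transform gives $\mathrm{Pf}=(\e\, z\partial_z+\cJ^{\lambda_1})\mathrm{Pf}^L$, where $L=C_{n-1}$ and each current is written as $\sum_k(\cdot)_kz^{-k/2}$. Hence every element of $\mathcal S$ is linear in the elements of the corresponding space for $L$, with coefficients built from $\cJ^{\lambda_1}$. As before, the claim follows at $\mu_1=a_1$. The $Y_j$ have degree at most $2N<2n$, so Lemma~\ref{transfer} applies. In particular
\begin{equation}
\mathrm{Pf}_1\ket R\ \propto\ \prod_{f=1}^N(\mu_f-\e/2)\,\ket R .
\end{equation}

\subsubsection{$G_2$}

Here $\delta=2$, and $w_i-2k\le2$ for every positive mode. So only $Y_0$ appears in \eqref{rel}, and it is a polynomial in $\mu$ and $W_0^{(2)}$. On the Higgs locus $\mu$ and $a\cdot a$ are independent, so the vacuum component of \eqref{leviW} determines this polynomial.

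The mode $W^{(6)}_3$, and the mode of level 2 of the second current of weight 4, act by constants. The only other positive mode which acts nontrivially gives
\begin{equation}\label{G2}
W^{(4)}_1\ket{\mathbf 7}=\Big[(\mu-\e/2)^2+\frac{\e^2}{12}-\frac12\,\widehat{a\cdot a}\Big]\ket{\mathbf 7}.
\end{equation}
Indeed, by \eqref{fus} the vacuum eigenvalue of the bracket must equal $P_H$ on the wall $(\alpha,1,1)$ of the long simple root. There $P_H=(\mu-\e/2)^2-a_1^2/4$, and $a\cdot a=a_1^2/2+(\alpha\cdot a)^2/6$.

As a check, at $\mu=a_1$ this eigenvalue becomes $\frac13\prod_\pm\big(\frac12(3\lambda_1\pm\alpha)\cdot a-\e\big)$. It cancels the poles of level one for the other two positive long roots, as \eqref{restrict} requires.

\subsubsection{$F_4$}

Here $\delta=3$. The substitution $\mu=a_1$ gives a state for $B_3$, with $a_1$ as a parameter. Let $H$ be a positive wall of $B_3$ which is not a wall of $A_2$. Its root $\alpha$ is $\lambda_i$ or $\lambda_i+\lambda_j$, with $i,j\ge2$. The weight $\frac12(-\lambda_1+\lambda_2+\lambda_3+\lambda_4)$ of $\mathbf{26}$ contributes to $P_H$ a factor which has become
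\begin{equation}\label{second}
\tfrac12(3a_1-a_2-a_3-a_4).
\end{equation}

Since $P_H$ is monic in $\mu$, the residue divided by $P_H$ has poles only where $H$ meets other walls. The zero set of \eqref{second} in $H$ is not such an intersection. Indeed, a root in the span of $\alpha$ and $3\lambda_1-\lambda_2-\lambda_3-\lambda_4$, other than $\pm\alpha$, would have two nonzero coordinates in the ratio $3:-1$. So the second substitution $a_1=(a_2+a_3+a_4)/3$ removes the pole on $H$. Lemma~\ref{higgs} then gives \eqref{restrict}.

Every positive mode has $w_i-3k\le6$. A nonzero creation operator has degree at least 5 at level one, and at least 2 at higher levels. So only $Y_0$ appears in \eqref{rel}, and it is a polynomial in $\mu$, $W_0^{(2)}$ and $W_0^{(6)}$.

Finally, $\mu$, $\sum_ia_i^2$ and $\sum_{i<j,\pm}(a_i\pm a_j)^6$ are algebraically independent on the Higgs locus. To see this, take $\mu=0$. The ratio of the sextic to the cube of the quadric is $9$ at $(0,1,-1,0)$ and $23/3$ at $(0,1,1,-2)$. Hence the vacuum component of \eqref{leviW} determines the $f_{i,k}$. This completes the proof of Theorem~\ref{levi}. \qed

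\appendix

\section{The stable map compactification}\label{a:moduli}

We prove Proposition~\ref{moduli}. The bundle $E$ is trivial on $C\times\{\infty\}$, and $H^*(C,\cO(-\infty))=0$. So the direct images of $E_R(-D)$ on $\bP^1_y$ vanish near $y=\infty$. The zeroth direct image is torsion-free, hence zero. The first is a sheaf $\mathcal T_R$ of finite length. Thus $E_R(-D)$ has only the cohomology $V_R=H^0(\mathcal T_R)$, of dimension $kI(R)$ by Riemann--Roch.

For the adjoint representation, this says that the framed bundle has no obstructions and no infinitesimal automorphisms. So $M_k$ is smooth over the stack of pairs $(C,\pi)$, with relative tangent bundle $V_{\rm adj}$. That stack is smooth of dimension zero, and $C=\bP^1$ is its open dense point.

Now fix a faithful representation $G\subset\mathrm{SL}(N)$, and let $E$ denote the associated vector bundle. The complex $R\pi_*E$ has torsion-free zeroth cohomology and first cohomology of finite length. Near $D$ it is a framed vector bundle, so it can be transferred to $\bP^2$. Families of such complexes are equivalent to families of ADHM data $(B_1,B_2,I,J)$ with no stability condition \cite[Sec.~5]{BFG}. This defines the map from $M_k$ to the affine ADHM quotient.

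The matrix $B_2$ is multiplication by $y$ on $H^0(\mathcal T)$, so $\tau(y)=\det(y-B_2)$ annihilates $\mathcal T$. The sheaf $\mathcal T$ is the obstruction to extending sections from $x=\infty$ along $C$. Therefore the framing extends to a trivialization wherever $\tau\ne0$. Since $\det E$ is trivial, we have
\begin{equation}
\tau\,\cO^N\subset E\subset\tau^{1-N}\cO^N\qquad\text{over }C\times\bC_y .
\end{equation}
The $G$-lattices between these bounds form a projective subscheme $\mathrm{Gr}_\tau$ of the Beilinson--Drinfeld Grassmannian, in a projective family over the space of monic polynomials $\tau$. The bundle $E$ is the same as a map $C\to\mathrm{Gr}_\tau$. Its instanton number on a component is proportional to the degree of the ample determinant line bundle. So $M_k$ is locally closed in the space of stable maps to the fibres $\bP^1_x\times\mathrm{Gr}_\tau$. It is therefore a separated Deligne--Mumford stack of finite type. At a torus fixed point $\tau$ is a power of $y$, and $\mathrm{Gr}_\tau$ lies in the ordinary affine Grassmannian.

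For properness, take a family of smooth instantons over a punctured formal disc which has a limit in the ADHM quotient. After a finite base change the ADHM data extend over the disc, because the Gieseker resolution is proper. Then $\tau$ extends, and the monad defines a framed vector bundle near $x=\infty$. The map to $\mathrm{Gr}_\tau$ is thus already regular there. Its stable limit has no bubble at $x=\infty$, and so lies in $M_k$. \qed

\section{The twisted Kac determinant}\label{a:det}

We prove Lemma~\ref{poly} for kets. The top part of $W^{(w_i)}_{-k}\ket a$ is $dp_i(a)\cdot\cJ_{-k}$ plus a polynomial in oscillators of lower level. The $dp_i(a)$ are linearly independent, and each lies in an eigenspace of $\sigma$. So these top parts freely generate the polynomial ring $F$ over $\bC(\mathfrak t)$. The top part of $X\ket a$ is the corresponding product. Hence the $X\ket a$ form a basis over $\bC(\mathfrak t)$, and
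\begin{equation}\label{maxdeg}
\deg\sum_Xy_XX\ket a=\max_X\,(\deg y_X+\deg X).
\end{equation}

Let $\mathcal D_k(a)$ be the determinant of this basis at level $k$, relative to the oscillator monomials. Put $\mathsf p(k)=\dim F_k$. Each occurrence of a mode $W_{-s}^{(w_i)}$ contributes $w_i-1$ to the degree of $\mathcal D_k$, and this mode occurs $\sum_{j\ge1}\mathsf p(k-js)$ times in all. For each $s$ we have
\begin{equation}
\sum_i(w_i-1)=\#\{\alpha>0:\ r_\alpha\text{ divides }s\},
\end{equation}
where the sum is over the generators which have a mode $-s$. If $r$ divides $s$, this is the usual identity for the exponents of $G$. Otherwise both sides equal $n(n-1)$, $n$, $3$ and $12$ for $B_n$, $C_n$, $G_2$ and $F_4$. Therefore $\deg\mathcal D_k\le\deg\Pi_k$, where
\begin{equation}
\Pi_k=\prod_{\alpha>0}\ \prod_{m,n\ge1}(\alpha\cdot a+m\e_1+n\e_2)^{\mathsf p(k-r_\alpha mn)}.
\end{equation}

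For a simple root, $\mathcal D_k(s_\alpha a)/\mathcal D_k(a)=\det\sR_\alpha$. By the Virasoro determinant, this equals $\Pi_k(s_\alpha a)/\Pi_k(a)$. So $\mathcal D_k/\Pi_k$ is Weyl invariant. Its poles can only lie on negative walls, and each negative wall is conjugate to a positive one. It is thus a polynomial of degree at most zero, hence a nonzero constant. This proves (a).

Part (b) follows from \eqref{SS} on the simple walls, and then by reflections on the other positive walls.

For (c), expand $v=\sum_Xy_XX\ket a$. The $y_X$ are Weyl invariant, since $\sR_\alpha X\ket a=X\ket{s_\alpha a}$. By (a) their poles lie on negative walls, so they are polynomials. The bound on the degree is \eqref{maxdeg}. \qed

\section{Matching the residues of the pure theory}\label{a:match}

We prove Proposition~\ref{match}. By Lemma~\ref{overlap}, the series $\sum_kq^k\bra\cG\hat p\ket\cG_k=p+O(q)$ satisfies a recursion of the form \eqref{rec}, for every invariant polynomial $p$. Its coefficients $\rho'_H$ are Weyl covariant, and equal $\tilde\kappa_H\kappa_H$ on the simple walls. We show that $\rho'_H=\rho_H$ by induction on $k=\ell_H$.

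Suppose that this holds at lower levels, and put $e_H=\rho'_H-\rho_H$ for the walls of level $k$. Compare the series above with $Z[p]$ from \eqref{Zp}. A first discrepancy at an order $j<k$ is an invariant polynomial $p'$, and is removed by adding $q^jZ[p']$. At order $k$ we then obtain a rational function $\Delta[p]$. It has at most simple poles, all on walls of level $k$, with residues
\begin{equation}\label{linked}
\lim_{h_H\to0}h_H\Delta[p]=e_H(a)\,p(a^H).
\end{equation}
For $p=1$ no adjustment is needed, since \eqref{logZ} holds on both sides, and $\deg\Delta[1]\le2-2h^\vee k$. At most $2mn$ walls of level $k$ are parallel to $H=(\alpha,m,n)$, including $H$ itself. Hence
\begin{equation}\label{dege}
\deg e_H\le2-2h^\vee k+2mn .
\end{equation}
We will show that $e_H$ has too few poles to decay this fast.

\paragraph{Location of the poles.}
Let $H'$ be a wall of level $k$ which is not parallel to $H$. Call it \emph{linked} to $H$ if $a^{H'}$ and $a^H$ are Weyl conjugate for generic $a\in H\cap H'$. We claim that the denominator of $e_H$ divides the product of the $h_{H'}$ over the linked walls.

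Let $a_0$ be a generic point of an intersection, and let $H_1=H,H_2,\dots,H_t$ be the walls of level $k$ through it. Restrict to a transverse plane through $a_0$, and write $\Delta[p]=N_p/(h_{H_1}\cdots h_{H_t})$ with $N_p$ regular at $a_0$. Choose an invariant polynomial $p_0$ which is nonzero at $a_0^H$ and vanishes at $a_0^{H_j}$ for every unlinked $H_j\neq H$. Take $p=p_0^t$.

By \eqref{linked}, on the line $H_j$ we have $N_p=N_1\,p(a^{H_j})$. So on each unlinked line $N_p$ vanishes to order at least $t$ at $a_0$. Each Taylor coefficient of $N_p$ of order less than $t$ is therefore divisible by the product of the unlinked $h_{H_j}$. Restricting to $H$ proves the claim.

\paragraph{Counting the linked walls.}
Let $H'=(\beta,m',n')$ be linked to $H$, and let $\Psi$ be the set of roots in the plane spanned by $\alpha$ and $\beta$. For $a\in H\cap H'$, the projection of $a$ to this plane is $\e_1\xi_1+\e_2\xi_2$, with rational vectors $\xi_1,\xi_2$ such that $\alpha\cdot\xi_1=m$ and $\alpha\cdot\xi_2=n$. The projections of $a^H$ and $a^{H'}$ are $\e_1\xi_1+\e_2s_\alpha\xi_2$ and $\e_1\xi_1+\e_2s_\beta\xi_2$.

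The conjugating element $w$ fixes the orthogonal complement of the plane, so it lies in the Weyl group of $\Psi$. It satisfies
\begin{equation}
w\xi_1=\xi_1,\qquad ws_\alpha\xi_2=s_\beta\xi_2 .
\end{equation}
We have $w\ne1$, as $\alpha$ and $\beta$ are independent. So $w$ is a reflection $s_\gamma$ fixing $\xi_1$, and $s_\beta s_\gamma s_\alpha$ is a reflection $s_{\gamma'}$ fixing $\xi_2$. The pair $(s_\gamma,s_{\gamma'})$ determines $\xi_1$, $\xi_2$ and $H'$. Neither reflection equals $s_\alpha$, and $s_{\gamma'}\ne s_\alpha s_\gamma s_\alpha$.

If $\Psi$ has $n_\Psi$ positive roots, it thus contributes at most $(n_\Psi-1)(n_\Psi-2)$ linked walls. This is $0$, $2$ and $6$ for $A_1\times A_1$, $A_2$ and $B_2$.

For $B_2$ and long $\alpha$ we need a finer count. Use coordinates in which $\alpha=e_1+e_2$. Then $\xi_1$ is one of $(m,0)$, $(0,m)$, $(m/2,m/2)$, and similarly for $\xi_2$. Two of the six pairs give $\beta=\pm(e_1-e_2)$. Two give a short $\beta$ with $m'=m/2$, and two give a short $\beta$ with $n'=n/2$. Since $m'$ and $n'$ are integers, there are at most $2mn$ linked walls.

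Now let $G\ne G_2$, and let $\nu$ be the total number of linked walls. Using $I(\mathrm{adj})=2h^\vee$, we have
\begin{equation}
\sum_{\beta>0,\ \beta\ne\pm\alpha}(\beta\cdot\alpha^\vee)^2=2h^\vee r_\alpha-4 .
\end{equation}
Each $A_2$ contributes 2 to this sum. Each $B_2$ contributes 2 if $\alpha$ is long and 8 if $\alpha$ is short. A short root lies in at least one $B_2$. Therefore
\begin{equation}\label{nu}
\nu\le k(2h^\vee-4)\quad(\alpha\text{ long},\ k=mn),\qquad \nu\le4h^\vee-6\quad(\alpha\text{ short},\ k=2mn).
\end{equation}

\paragraph{Levels $k\ge2$.}
In both cases \eqref{dege} and \eqref{nu} give $\deg e_H<-\nu$, so $e_H=0$.

For $G_2$ we count all the walls of level $k$. There are $6d(k)+6d(k/3)$ of them, where $d$ counts divisors and vanishes on non-integers. This is at most $6k$, because $d(3j)\le2d(j)$. Since $\deg\Delta[1]\le2-8k<-6k$, we get $\Delta[1]=0$.

\paragraph{Level one.}
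Here the argument above applies to $\rho_H$ and $\rho'_H$ separately. Each has degree at most $4-2h^\vee$, and its denominator divides the same product of at most $2h^\vee-4$ linear forms. So $\rho'_H=c\,\rho_H$. The constant $c$ is the same for all long roots, by Weyl covariance. For $G_2$, both one-instanton terms have at most six poles and degree at most $-6$, which gives the same conclusion.

Suppose that $c=0$. Then $\kappa_H$ or $\tilde\kappa_H$ vanishes on a simple wall of level one; say it is $\kappa_H$. Any two positive long roots are connected by simple reflections through positive roots. So the component of level one of $\ket\cG$ has no poles at all. Its degree is at most $2-h^\vee\le0$, so it vanishes by Lemma~\ref{poly}(c). This contradicts \eqref{pure}. Hence $c\ne0$, and rescaling $W^{(h^\vee)}$ sets $c=1$. \qed

\begin{thebibliography}{99}
\small

\bibitem{Nek} N.~Nekrasov, ``Seiberg--Witten prepotential from instanton counting,'' hep-th/0206161.

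\bibitem{AGT} L.~F.~Alday, D.~Gaiotto and Y.~Tachikawa, ``Liouville correlation functions from four-dimensional gauge theories,'' arXiv:0906.3219.

\bibitem{Wyl} N.~Wyllard, ``$A_{N-1}$ conformal Toda field theory correlation functions from conformal $\mathcal N=2$ $SU(N)$ quiver gauge theories,'' arXiv:0907.2189.

\bibitem{Gai} D.~Gaiotto, ``Asymptotically free $\mathcal N=2$ theories and irregular conformal blocks,'' arXiv:0908.0307.

\bibitem{KMST} C.~A.~Keller, N.~Mekareeya, J.~Song and Y.~Tachikawa, ``The ABCDEFG of instantons and W-algebras,'' arXiv:1111.5624.

\bibitem{SV} O.~Schiffmann and E.~Vasserot, ``Cherednik algebras, W-algebras and the equivariant cohomology of the moduli space of instantons on $\mathbb A^2$,'' arXiv:1202.2756.

\bibitem{MO} D.~Maulik and A.~Okounkov, ``Quantum groups and quantum cohomology,'' arXiv:1211.1287.

\bibitem{BFN} A.~Braverman, M.~Finkelberg and H.~Nakajima, ``Instanton moduli spaces and W-algebras,'' arXiv:1406.2381.

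\bibitem{FL} V.~A.~Fateev and A.~V.~Litvinov, ``On AGT conjecture,'' arXiv:0912.0504.

\bibitem{HJS} L.~Hadasz, Z.~Jask\'olski and P.~Suchanek, ``Proving the AGT relation for $N_f=0,1,2$ antifundamentals,'' arXiv:1004.1841.

\bibitem{MRZ} Y.~Matsuo, C.~Rim and H.~Zhang, ``Construction of Gaiotto states with fundamental multiplets through degenerate DAHA,'' arXiv:1405.3141.

\bibitem{Neg} A.~Negu\c t, ``Exts and the AGT relations,'' arXiv:1510.05482.

\bibitem{HKS} L.~Hollands, C.~A.~Keller and J.~Song, ``From SO/Sp instantons to W-algebra blocks,'' arXiv:1012.4468.

\bibitem{KT} H.~Kanno and M.~Taki, ``Generalized Whittaker states for instanton counting with fundamental hypermultiplets,'' arXiv:1203.1427.

\bibitem{KKLLS} J.~Kim, S.-S.~Kim, K.-H.~Lee, K.~Lee and J.~Song, ``Instantons from blow-up,'' arXiv:1908.11276.

\bibitem{Pog} R.~Poghossian, ``Recursion relations in CFT and $\mathcal N=2$ SYM theory,'' arXiv:0909.3412.

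\bibitem{SB} E.~Sysoeva and A.~Bykov, ``Recurrence relation for instanton partition function in $SU(N)$ gauge theory,'' arXiv:2209.14949.

\bibitem{Br} A.~Braverman, ``Instanton counting via affine Lie algebras I,'' math/0401409.

\bibitem{Giv1} A.~Givental, ``Equivariant Gromov--Witten invariants,'' alg-geom/9603021.

\bibitem{CG} T.~Coates and A.~Givental, ``Quantum Riemann--Roch, Lefschetz and Serre,'' math/0110142.

\bibitem{Giv2} A.~Givental, ``Symplectic geometry of Frobenius structures,'' math/0305409.

\bibitem{FF} B.~Feigin and E.~Frenkel, ``Quantization of the Drinfeld--Sokolov reduction,'' Phys.\ Lett.\ B {\bf 246} (1990) 75.

\bibitem{FBZ} E.~Frenkel and D.~Ben-Zvi, \emph{Vertex Algebras and Algebraic Curves}, 2nd ed., AMS, 2004, Chapter~15.

\bibitem{BDM} K.~Barron, C.~Dong and G.~Mason, ``Twisted sectors for tensor product vertex operator algebras associated to permutation groups,'' Commun.\ Math.\ Phys.\ {\bf 227} (2002) 349.

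\bibitem{IK} K.~Iohara and Y.~Koga, \emph{Representation Theory of the Virasoro Algebra}, Springer, 2011.

\bibitem{BFG} A.~Braverman, M.~Finkelberg and D.~Gaitsgory, ``Uhlenbeck spaces via affine Lie algebras,'' math/0301176.

\end{thebibliography}

\end{document}
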